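\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\cZ{\mathcal Z}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Out}{Out}

\title[Centralizers of accessible diffeomorphisms]{A note on centralizers of accessible partially hyperbolic diffeomorphisms and Smale's problem in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the centralizer of an accessible partially hyperbolic diffeomorphism of a closed $3$-manifold is virtually cyclic, unless an iterate is the time-one map of an Anosov flow or the diffeomorphism commutes with a circle action. Nothing is assumed about invariant volumes, center foliations or homotopy classes. We deduce that a $C^\infty$ open and dense set of partially hyperbolic diffeomorphisms of any closed $3$-manifold have trivial centralizer, which answers Smale's question on centralizers for this class of maps.
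\end{abstract}

\maketitle

\section{Introduction}

The aim of this note is to determine, up to finite index, the centralizer of every accessible partially hyperbolic diffeomorphism in dimension $3$. Let $M$ be a closed connected $3$-manifold. A diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if it preserves a continuous splitting $TM=E^s\oplus E^c\oplus E^u$ into line bundles and if, for some Riemannian metric and at every point,
\[
\|Df|_{E^s}\|<\|Df|_{E^c}\|<\|Df|_{E^u}\| \qquad\text{and}\qquad \|Df|_{E^s}\|<1<\|Df|_{E^u}\|.
\]
The bundles $E^s$ and $E^u$ are tangent to foliations $W^s$ and $W^u$, and $f$ is \emph{accessible} if any two points can be joined by finitely many arcs in leaves of these foliations. We write $\cZ(f)$ for the group of $C^1$ diffeomorphisms commuting with $f$, with the $C^1$ topology, and $\cZ^\infty(f)$ for the subgroup of $C^\infty$ ones.

\begin{theorem}\label{thm_main}
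Let $f\colon M\to M$ be an accessible partially hyperbolic diffeomorphism of class $C^2$. Then $\cZ(f)$ is a Lie group of dimension at most one, the quotient $\cZ(f)/\langle f\rangle$ is compact, and exactly one of the following holds.
\begin{enumerate}
\item\label{it_cyclic} The group $\langle f\rangle$ has finite index in $\cZ(f)$.
\item\label{it_flow} The map $f$ commutes with a $C^1$ Anosov flow $\psi^t$ such that $f^k=\psi^1$ for some $k\geq 1$, and $\{\psi^t\}_{t\in\R}$ has finite index in $\cZ(f)$.
\item\label{it_circle} The map $f$ commutes with a locally free $C^1$ circle action tangent to $E^c$, and $\langle f\rangle\times S^1$ has finite index in $\cZ(f)$. In this case a finite cover of $M$ is a circle bundle over the torus.
\end{enumerate}
If $f$ is $C^\infty$, then so are the flow and the circle action. Hence the same alternative holds for $\cZ^\infty(f)$.
\end{theorem}

\begin{rem}
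Time-one maps of geodesic flows of hyperbolic surfaces are in case~(\ref{it_flow}), and partially hyperbolic automorphisms of Heisenberg nilmanifolds are in case~(\ref{it_circle}). Accessibility cannot be dropped. An automorphism of $\mathbb T^3$ may have a centralizer containing $\Z^2$, and the product of an Anosov map of $\mathbb T^2$ with the identity of $S^1$ has an infinite dimensional centralizer.
\end{rem}

Alternatives of this kind were discovered by Damjanovi\'c, Wilkinson and Xu \cite{DWX21}. They treated volume preserving perturbations of certain algebraic and geometric models, in all dimensions, among them the time-one maps of geodesic flows in negative curvature. In dimension $3$, the problem has since been studied one class of maps at a time. Barthelm\'e and Gogolev \cite{BG21} treated volume preserving discretized Anosov flows, with applications to maps homotopic to the identity on Seifert and hyperbolic manifolds. Gan, Shi, Xu and Zhang \cite{GSXZ22} treated maps of $\mathbb T^3$ homotopic to an Anosov automorphism, and non-toral nilmanifolds were dealt with in \cite{DWX24}.

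All of these works start from a topological model for the center foliation. They leave out the anomalous examples of \cite{BGHP20}, which have infinite order in the mapping class group and need not have a center foliation at all, and the double translations constructed in the appendix of \cite{BM25}. As far as we know, the centralizers of these maps had not been determined. They belong to the class of \emph{collapsed Anosov flows} of \cite{BFP23}. Fenley and Potrie proved that a partially hyperbolic diffeomorphism with no wandering points is accessible if $M$ is hyperbolic \cite{FP22}, and also if it is a collapsed Anosov flow and $\pi_1(M)$ is not virtually solvable \cite{FP24}. Since $\pi_1(M)$ is virtually nilpotent in case~(\ref{it_circle}), we obtain the following.

\begin{corollary}\label{cor_caf}
Let $f\colon M\to M$ be a $C^\infty$ partially hyperbolic diffeomorphism with no wandering points, for instance a volume preserving one. Assume that $M$ is hyperbolic, or that $f$ is a collapsed Anosov flow and $\pi_1(M)$ is not virtually solvable. Then either $\langle f\rangle$ has finite index in $\cZ(f)$, or an iterate of $f$ is the time-one map of a $C^\infty$ Anosov flow which has finite index in $\cZ(f)$.
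\end{corollary}

\begin{rem}
By the recent classification of transitive partially hyperbolic diffeomorphisms (see \cite{BM25} for an account), collapsed Anosov flows are the general case when $\pi_1(M)$ is not virtually solvable. None of our proofs uses this classification.
\end{rem}

Our main application concerns the twelfth problem of Smale \cite{Sma98}, which asks whether every diffeomorphism can be $C^r$ approximated by one that commutes only with its own iterates. For $r=1$ the answer is yes, by Bonatti, Crovisier and Wilkinson \cite{BCW09}. For $r=\infty$, Palis and Yoccoz \cite{PY89} answered it for Axiom~A maps with strong transversality. In the partially hyperbolic setting, Burslem \cite{Bur04} obtained discrete centralizers on a $C^1$ open and dense set, and trivial centralizers for generic maps near certain skew products and time-one maps. We settle the problem for all partially hyperbolic maps in dimension $3$.

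\begin{theorem}\label{thm_smale}
Let $M$ be a closed connected $3$-manifold.
\begin{enumerate}
\item\label{it_virtual} For each integer $r\geq 2$ and for $r=\infty$, there is a $C^r$ open and dense set of partially hyperbolic diffeomorphisms $f$ of $M$ for which $\langle f\rangle$ has finite index in $\cZ(f)$.
\item\label{it_trivial} There is a $C^\infty$ open and dense set of partially hyperbolic diffeomorphisms $f$ of $M$ for which $\cZ^\infty(f)=\langle f\rangle$.
\end{enumerate}
\end{theorem}

The scheme of the proof of Theorem~\ref{thm_main} resembles that of the following result on self orbit equivalences.

\begin{theorem*}[Barthelm\'e--Gogolev, part of {\cite[Theorem 1.1]{BG19}}]
Let $\psi^t$ be a transitive Anosov flow on $M$ which is not orbit equivalent to a finite cover of the geodesic flow of a hyperbolic surface or orbifold. Then either all self orbit equivalences homotopic to the identity preserve each orbit, or there is a self orbit equivalence $\eta$ with the following property: for each self orbit equivalence $h$ homotopic to the identity, there is a unique $j\in\Z$ such that $h\circ\eta^j$ preserves each orbit.
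\end{theorem*}

Their idea is to correct $h$ by a power of $\eta$ so as to control it at one orbit, and then to pass the control along stable and unstable leaves, which $h$ must respect. In this way a single power is seen to work everywhere. Our treatment of an element of $\cZ(f)$ is analogous. The role of $\eta$ is played by $f$, and what is passed along the leaves is a bound on the derivative. There is an apparent obstacle: there are two derivatives to control, the stable and the unstable one, and only one integer to choose. Lemma~\ref{lem_no_contraction} removes it, by showing that a symmetry which strongly contracts both directions at one point would shrink the whole manifold.

The theorem of Barthelm\'e and Gogolev also gives more information about the finite quotient in case~(\ref{it_flow}).

\begin{corollary}\label{cor_out}
Let $f$ be a $C^\infty$ diffeomorphism in case~(\ref{it_flow}) of Theorem~\ref{thm_main}. Suppose that $\psi^t$ is transitive and not orbit equivalent to a finite cover of the geodesic flow of a hyperbolic surface or orbifold. Then $\cZ(f)/\{\psi^t\}$ embeds in $\Out(\pi_1(M))$.
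\end{corollary}

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

We refer to \cite{HPS77,Wil13} for background on partial hyperbolicity. In this section $f$ is as in Theorem~\ref{thm_main}, and $\cZ=\cZ(f)$. Since the partially hyperbolic splitting is unique, every $g\in\cZ$ preserves the three bundles, and hence the foliations $W^s$ and $W^u$. For $\sigma\in\{s,c,u\}$ we put
\[
J^\sigma_g(x)=\log\|Dg|_{E^\sigma(x)}\|,\qquad\text{so that}\qquad J^\sigma_{gh}(x)=J^\sigma_g(hx)+J^\sigma_h(x).
\]
The functions $J^\sigma_g$ are continuous. The functions $J^\sigma_f$ are H\"older, because $f$ is $C^2$ and its invariant bundles are H\"older. Fix $0<\kappa<\Lambda$ such that $J^u_f$ and $-J^s_f$ take values in $[\kappa,\Lambda]$.

A \emph{leg} of type $\tau\in\{s,u\}$ is a compact arc $[x,y]$, possibly a point, in a leaf of $W^\tau$. Its length is denoted by $|x,y|$. By a Baire category argument, accessibility is uniform \cite[Section 4]{Wil13}: there is $N$ such that any two points of $M$ are joined by a path made of $N$ legs of length at most $1$.

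We use two classical quantities attached to a leg $[x,y]$ of type $\tau$. The first is the functional of Katok and Kononenko \cite{KK96},
\[
P^\sigma(x,y)=\lim_{n\to+\infty}\big(J^\sigma_{f^{\pm n}}(x)-J^\sigma_{f^{\pm n}}(y)\big),
\]
where the sign is $+$ if $\tau=s$ and $-$ if $\tau=u$. For each $R$, the endpoints of the legs of a given type and of length at most $R$ form a compact subset of $M\times M$. The limit is uniform on this set, because $J_f^\sigma$ is H\"older and $f^{\pm n}$ contracts the leg exponentially. So $P^\sigma$ is uniformly continuous on it. Let $K(R)$ be a bound for all the $|P^\sigma|$ on legs of length at most $R$, and let $K=K(1)$.

The second quantity is the affine length (see \cite{KL91}),
\[
\ell(x,y)=\int_{[x,y]}e^{-P^\tau(x,z)}\,dz,
\]
where $dz$ is arc length. It is strictly increasing as $y$ moves away from $x$ in a half leaf.

\begin{lemma}\label{lem_transport}
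Let $g\in\cZ$ and let $[x,y]$ be a leg of type $\tau$. Then, for $\sigma\in\{s,c,u\}$,
\begin{align}
J^\sigma_g(y)-J^\sigma_g(x)&=P^\sigma(gx,gy)-P^\sigma(x,y),\label{eq_J}\\
\ell(gx,gy)&=e^{J^\tau_g(x)}\,\ell(x,y).\label{eq_ell}
\end{align}
\end{lemma}

\begin{proof}
Since $g$ commutes with $f^n$, we have
\[
J^\sigma_g(f^nx)+J^\sigma_{f^n}(x)=J^\sigma_{f^n}(gx)+J^\sigma_g(x).
\]
Subtract the same identity at $y$, and let $n\to+\infty$ if $\tau=s$, or $n\to-\infty$ if $\tau=u$. The term $J^\sigma_g(f^nx)-J^\sigma_g(f^ny)$ tends to $0$ by uniform continuity of $J^\sigma_g$, and we get \eqref{eq_J}. A change of variables followed by \eqref{eq_J} gives
\[
\ell(gx,gy)=\int_{[x,y]}e^{J^\tau_g(z)-P^\tau(gx,gz)}\,dz=\int_{[x,y]}e^{J^\tau_g(x)-P^\tau(x,z)}\,dz,
\]
which is \eqref{eq_ell}.
\end{proof}

\begin{lemma}\label{lem_lengths}
Let $[x,y]$ be a leg.
\begin{enumerate}
\item If $|x,y|\leq 1$, then $\ell(x,y)\leq e^K$.
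\item If $\ell(x,y)<e^{-K}$, then $|x,y|\leq e^K\ell(x,y)<1$.
\item For each $A$ there is $R$, independent of the leg, such that $\ell(x,y)\leq A$ implies $|x,y|\leq R$.
\end{enumerate}
\end{lemma}

\begin{proof}
On legs of length at most $1$ we have $e^{-K}|x,y|\leq\ell(x,y)\leq e^K|x,y|$. Together with the monotonicity of $\ell$, this gives the first two items. For the third, choose $n\geq 0$ with $e^{-\kappa n}A<e^{-K}$. By \eqref{eq_ell} and the second item, the image of the leg under $f^{n}$ (if it is stable) or $f^{-n}$ (if it is unstable) has length less than $1$. So $R=e^{\Lambda n}$ works.
\end{proof}

The next three lemmas turn information at one point into information on all of $M$.

\begin{lemma}\label{lem_pin}
Suppose that $g\in\cZ$ fixes a point $x$ and that $Dg$ is the identity on $E^s(x)$ and on $E^u(x)$. Then $g=\id$.
\end{lemma}

\begin{proof}
Let $\tau\in\{s,u\}$. The map $g$ preserves both halves of $W^\tau(x)$, and it preserves $\ell(x,\cdot)$ by \eqref{eq_ell}. So it fixes $W^\tau(x)$ pointwise. By \eqref{eq_J}, the functions $J^s_g$ and $J^u_g$ vanish on this leaf. Along the leaf, $Dg$ therefore acts on $E^s$ and on $E^u$ by $\pm1$, and the signs are $+$ by continuity. Thus every point of $W^\tau(x)$ satisfies the hypothesis made on $x$. By accessibility, so does every point of $M$.
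\end{proof}

\begin{lemma}\label{lem_compact}
For $x\in M$ and $A>0$, the set
\[
\cZ_A=\{g\in\cZ:\ |J^s_g(x)|\leq A,\ |J^u_g(x)|\leq A\}
\]
is compact in the $C^1$ topology.
\end{lemma}

\begin{proof}
For each $y\in M$, fix a path $x=x_0,x_1,\dots,x_N=y$ with legs of length at most $1$. Let $g\in\cZ_A$, and suppose that we have an upper bound for $J^s_g(x_i)$ and $J^u_g(x_i)$. By \eqref{eq_ell} and Lemma~\ref{lem_lengths}, it yields a bound $R_i$ for $|gx_i,gx_{i+1}|$. Then \eqref{eq_J} gives
\[
|J^\sigma_g(x_{i+1})-J^\sigma_g(x_i)|\leq K(R_i)+K,\qquad \sigma\in\{s,c,u\}.
\]
After $N$ steps we find $R$ and $A'$, depending on $A$ but not on $g$ or $y$, such that all the legs $[gx_i,gx_{i+1}]$ have length at most $R$ and $|J^\sigma_g(y)-J^\sigma_g(x)|\leq A'$ for the three values of $\sigma$.

In particular $J^s_g$ and $J^u_g$ are uniformly bounded, and $J^c_g$ has uniformly bounded oscillation. The function $\log|\det Dg|$ vanishes somewhere, since $g$ is a diffeomorphism of a closed connected manifold. It differs from $J^s_g+J^c_g+J^u_g$ by a term which is bounded in terms of the angles of the splitting. Hence $J^c_g$ is uniformly bounded too, and so are $\|Dg\|$ and $\|Dg^{-1}\|$.

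Let $(g_n)$ be a sequence in $\cZ_A$. After extraction, $g_n$ and $g_n^{-1}$ converge uniformly and $Dg_n(x)$ converges. By \eqref{eq_J},
\[
J^\sigma_{g_n}(y)=J^\sigma_{g_n}(x)+\sum_{i=0}^{N-1}\big(P^\sigma(g_nx_i,g_nx_{i+1})-P^\sigma(x_i,x_{i+1})\big).
\]
As $P^\sigma$ is uniformly continuous on legs of length at most $R$, the sequence $(J^\sigma_{g_n})$ is uniformly Cauchy.

It remains to control signs. For $n$ and $m$ large, the points $g_n(y)$ and $g_m(y)$ are close for all $y$. So the images of a nonzero vector of $E^\sigma(y)$ under $Dg_n$ and $Dg_m$ have either nearly equal or nearly opposite directions. This alternative is locally constant in $y$, and the directions are nearly equal at $y=x$. Therefore $Dg_n$ converges uniformly. The limit of $g_n$ is a $C^1$ diffeomorphism, and it lies in $\cZ_A$.
\end{proof}

\begin{lemma}\label{lem_no_contraction}
There is $C>0$ such that $\max\{J^s_g(x),J^u_g(x)\}>-C$ for all $g\in\cZ$ and all $x\in M$.
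\end{lemma}

\begin{proof}
Choose $C>2KN$ so large that $Ne^{2KN-C}<\frac12\diam M$. Suppose that $J^s_g(x)\leq -C$ and $J^u_g(x)\leq -C$. Let $y\in M$, and take a path $x=x_0,\dots,x_N=y$ with legs of length at most $1$. We show by induction on $i$ that
\[
J^s_g(x_i)\leq -C+2Ki\qquad\text{and}\qquad J^u_g(x_i)\leq -C+2Ki.
\]
Assume this for some $i<N$. Whatever the type of the next leg, \eqref{eq_ell} gives
\[
\ell(gx_i,gx_{i+1})\leq e^{-C+2Ki+K}\leq e^{2KN-C-K}<e^{-K}.
\]
By Lemma~\ref{lem_lengths}, we get $|gx_i,gx_{i+1}|\leq e^{2KN-C}<1$. Both terms on the right of \eqref{eq_J} are then at most $K$ in absolute value, which completes the induction.

Adding up the lengths of the image legs, we find $d(gx,gy)\leq Ne^{2KN-C}<\frac12\diam M$. Since $y$ is arbitrary, $g$ is not onto. This is a contradiction.
\end{proof}

We also need two standard facts about transformation groups, due to Bochner, Montgomery and Kuranishi.

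\begin{theorem}[see {\cite[Chapter V]{MZ55}}]\label{thm_MZ}
A locally compact group acting continuously and effectively on a connected manifold by $C^1$ diffeomorphisms is a Lie group. If a Lie group $G$ acts continuously on $M$ by $C^r$ diffeomorphisms, where $1\leq r\leq\infty$, then the action $G\times M\to M$ is $C^r$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Fix $x\in M$. The set $\cZ_1$ is a compact neighborhood of the identity by Lemma~\ref{lem_compact}, so $\cZ$ is a Lie group by Theorem~\ref{thm_MZ}. The subgroup $\langle f\rangle$ is central. It is discrete, since $|J^u_{f^n}(x)|\geq\kappa|n|$.

We first show that $\cZ/\langle f\rangle$ is compact. Let $g\in\cZ$. When $n$ increases by $1$, the difference $J^u_{f^ng}(x)-J^s_{f^ng}(x)$ increases by an amount in $[2\kappa,2\Lambda]$. So there is $n\in\Z$ such that $h=f^ng$ satisfies
\[
0\leq J^u_h(x)-J^s_h(x)<2\Lambda.
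\]
Lemma~\ref{lem_no_contraction} gives $J^u_h(x)>-C$. The same lemma, applied to $h^{-1}$ at the point $h(x)$, gives $J^s_h(x)<C$. Hence $h\in\cZ_{C+2\Lambda}$, and this compact set meets every coset of $\langle f\rangle$.

Let $\cZ^0$ be the identity component of $\cZ$. Its image in $\cZ/\langle f\rangle$ is the identity component of a compact Lie group. Therefore $\langle f\rangle\cZ^0$ has finite index in $\cZ$.

Next we bound the dimension. Let $\psi^t$ be a one-parameter subgroup of $\cZ$. By Theorem~\ref{thm_MZ} it is a $C^1$ flow, generated by a continuous vector field $X$, and $f_*X=X$. The components of $X$ along $E^s$ and $E^u$ are bounded and $f$-invariant, so they vanish. Thus $X$ is a section of $E^c$.

Suppose that $X(z)=0$. Then the flow fixes $z$, so it preserves the leaves $W^s(z)$ and $W^u(z)$. Along each of these leaves, $X$ is tangent both to the leaf and to $E^c$, hence is zero. By accessibility $X\equiv0$. It follows that evaluation at $x$ embeds the Lie algebra of $\cZ$ in the line $E^c(x)$, and that a nontrivial one-parameter subgroup has no fixed point. This leaves three possibilities for $\cZ^0$.

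\smallskip
\emph{Case 1:} $\cZ^0$ is trivial. Then we are in case~(\ref{it_cyclic}).

\smallskip
\emph{Case 2:} $\cZ^0=\{\psi^t\}\cong\R$. The image of $\cZ^0$ in $\cZ/\langle f\rangle$ is a circle, so $\cZ^0$ contains $f^k$ for some $k\geq1$. We rescale time so that $f^k=\psi^1$. The flow preserves the splitting $E^s\oplus\R X\oplus E^u$, and its time-one map contracts $E^s$ and expands $E^u$. So it is Anosov, and we are in case~(\ref{it_flow}).

\smallskip
\emph{Case 3:} $\cZ^0\cong S^1$. The action is locally free and tangent to $E^c$, and $\cZ^0\cap\langle f\rangle$ is trivial. Let $\hat M$ be a component of the space of triples $(z,o^s,o^u)$, where $o^\tau$ is an orientation of $E^\tau(z)$. This is a finite cover of $M$, on which $\cZ^0$ acts through its derivatives.

If $h\in\cZ^0$ fixes $(z,o^s,o^u)$, then its eigenvalues on $E^s(z)$ and $E^u(z)$ are positive. They equal $1$ because $\cZ^0$ is compact, so $h=\id$ by Lemma~\ref{lem_pin}. Hence $\hat M$ is a principal circle bundle over a closed surface. The lifts of $E^s$ and $E^u$ project to two transverse oriented line fields on this surface, which is therefore a torus. We are in case~(\ref{it_circle}).

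\smallskip
Finally, assume that $f$ is $C^\infty$ and that $\cZ^0=\{\psi^t\}$ is nontrivial. We prove that the flow is $C^\infty$ by the bootstrap argument of \cite{AVW15}. The orbits of the flow form an $f$-invariant foliation $W^c$ tangent to $E^c$. Since the flow permutes the leaves of $W^s$ and of $W^u$, saturating them by orbits gives invariant foliations $W^{cs}$ and $W^{cu}$. Since $X$ is invariant and nowhere zero, $\sup_{n\in\Z}\|Df^n|_{E^c}\|<\infty$. So $f$ is $r$-normally hyperbolic and $r$-bunched for every $r$. Under these conditions the leaves of $W^c$, $W^{cs}$ and $W^{cu}$ are uniformly $C^\infty$, and so are the holonomies between center leaves along legs of bounded length \cite{HPS77,PSW97}.

The holonomy along a leg $[y,z]$ is the map $\psi^a(y)\mapsto\psi^a(z)$, for $a$ near $0$. Fix $t$, and join any point $y$ to $\psi^t(y)$ by $N$ legs of length at most $1$. The composition of their holonomies is the restriction of $\psi^t$ to a neighborhood of $y$ in its center leaf. Hence $\psi^t$ is uniformly $C^\infty$ along $W^c$.

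For $\tau\in\{s,u\}$, the function $P^\tau(y,\cdot)$ is uniformly $C^\infty$ along $W^\tau(y)$ near $y$. Indeed, $J^\tau_f$ is uniformly $C^\infty$ along $W^\tau$, and the leafwise derivatives of the contracting iterates of $f$ decay exponentially. So the signed affine length is a uniformly $C^\infty$ coordinate on the leaves. By \eqref{eq_ell}, $\psi^t$ is linear in these coordinates, hence uniformly $C^\infty$ along $W^s$ and $W^u$.

Journ\'e's lemma \cite{Jou88} states that a map which is uniformly $C^\infty$ along two transverse foliations with uniformly $C^\infty$ leaves is $C^\infty$. We apply it to $W^c$ and $W^s$ inside the leaves of $W^{cs}$, and then to $W^{cs}$ and $W^u$. It shows that each $\psi^t$ is $C^\infty$, and the flow is then $C^\infty$ by Theorem~\ref{thm_MZ}. In particular $\cZ^\infty(f)$ contains $\langle f\rangle\cZ^0$, which proves the last assertion of the theorem.
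\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_out}]
Each $g\in\cZ$ normalizes $\cZ^0\cong\R$ and commutes with $\psi^1=f^k$. So it commutes with the flow, and is in particular a self orbit equivalence. Suppose that $g$ is trivial in $\Out(\pi_1(M))$. As $M$ is aspherical, $g$ is homotopic to the identity.

We claim that $g$ preserves each orbit. By the theorem of Barthelm\'e and Gogolev, we only need to consider the case where $g\circ\eta^j$ preserves each orbit for a unique $j$. Some power $g^m$, with $m\geq1$, belongs to the flow, so $\eta^{jm}$ preserves each orbit. Uniqueness, applied to $h=\id$, gives $jm=0$. This proves the claim.

Now take $x$ with a dense orbit and write $g(x)=\psi^t(x)$. The maps $g$ and $\psi^t$ agree on this orbit, hence everywhere.
\end{proof}

\section{Proof of Theorem \ref{thm_smale}}

We use two approximation results for partially hyperbolic diffeomorphisms with one-dimensional center, both valid in the $C^r$ topology for $2\leq r\leq\infty$. First, the interior of the set of accessible maps is dense \cite{BHHTU08}. Second, by the $C^r$ closing lemma of Gan and Shi \cite{GS22}, the maps that have a periodic point are dense.

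A periodic point can be made hyperbolic by a local perturbation, and it then persists. So an open and dense set of maps are accessible and have a hyperbolic periodic point. In cases~(\ref{it_flow}) and~(\ref{it_circle}) of Theorem~\ref{thm_main}, the map preserves a nowhere vanishing section of $E^c$, so no periodic point is hyperbolic. This proves item~(\ref{it_virtual}).

From now on we work in the $C^\infty$ topology. It remains to remove the finite quotient $\cZ^\infty(f)/\langle f\rangle$. In the spirit of \cite{PY89}, we compare a normal form at a periodic point with a global invariant object, which for us is the bundle $E^u$.

Let $p$ be a periodic point of $f$, of least period $\nu$. Put $F=f^\nu$, and let $\lambda_s,\lambda_c,\lambda_u$ be the eigenvalues of $DF(p)$ along the three bundles. We call $(f,p)$ \emph{good} if the following conditions hold:
\begin{enumerate}
\item[G1] $f$ is in the interior of the set of accessible maps;
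\item[G2] all fixed points of $F$ are hyperbolic, and those outside the $f$-orbit of $p$ have stable eigenvalue different from $\lambda_s$;
\item[G3] $|\lambda_\sigma||\lambda_s|^n\neq|\lambda_{\sigma'}|$ for all $\sigma,\sigma'\in\{s,c,u\}$ and all $n\geq1$.
\end{enumerate}
These conditions are open, with $p$ replaced by its continuation, because only finitely many $n$ matter in G3. Every partially hyperbolic map is a limit of maps with a good point. To see this, start from an accessible map with a hyperbolic periodic point as above, make the fixed points of $F$ hyperbolic by the Kupka--Smale theorem, and adjust the eigenvalues by a perturbation near $p$.

So we fix a good pair $(f_0,p_0)$ and an arbitrarily small neighborhood $\cU$ of $f_0$, made of maps $f$ for which the continuation $p$ of $p_0$ is good. It suffices to find a nonempty open subset of $\cU$ on which $\cZ^\infty(f)=\langle f\rangle$.

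Choose unit vectors $v_\sigma\in E^\sigma(p)$ depending continuously on $f\in\cU$. Let $w\colon\R\to W^s(p)$ be the parametrization by signed affine length from $p$, with $w'(0)=v_s$. By \eqref{eq_ell}, we have $F(w(t))=w(\lambda_st)$. Thus $w$ is the Sternberg linearization of $F$ on the strong stable manifold of $p$. It is $C^\infty$, its germ at $0$ depends only on the germ of $F$ at $p$, and it varies continuously with $f$ in the $C^\infty$ topology on compact sets.

Fix an integer $d\geq2$ such that $|\lambda_u||\lambda_s|^{d-1}<\frac12$ on $\cU$. We call a continuous vector field $V(t)\in T_{w(t)}M$ \emph{regular} if, in a smooth chart at $p$, it is the sum of a polynomial in $t$ and a term $O(|t|^d)$. This does not depend on the chart.

\begin{lemma}\label{lem_frame}
For each $\sigma\in\{s,c,u\}$ there is a unique regular vector field $V_\sigma$ such that
\[
V_\sigma(0)=v_\sigma\qquad\text{and}\qquad DF\,V_\sigma(t)=\lambda_\sigma V_\sigma(\lambda_st).
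\]
It depends continuously on $(f,t)$.
\end{lemma}

\begin{proof}
In a chart, write $B(t)=DF(w(t))$, and look for $V_\sigma=Q+S$, where $Q=\sum_{n<d}Q_nt^n$, $Q_0=v_\sigma$ and $S=O(|t|^d)$. For $1\leq n<d$, the terms of order $n$ in the equation express $(B(0)-\lambda_\sigma\lambda_s^n)Q_n$ in terms of $Q_0,\dots,Q_{n-1}$. By G3, this determines $Q$ uniquely and continuously in $f$. What is left is an equation
\[
S(t)=\lambda_\sigma B(t)^{-1}S(\lambda_st)+E(t),
\]
where $E(t)=O(|t|^d)$ is known and the bound on it is locally uniform in $f$.

Choose a norm on $\R^3$ for which $\|B(0)^{-1}\|=|\lambda_s|^{-1}$. On a small interval around $0$, consider the Banach space of continuous $S$ with $\sup|S(t)|/|t|^d<\infty$. By the choice of $d$, the linear part of the right hand side is a contraction of this space, uniformly for nearby $f$. So there is a unique solution. It is given by a series which converges uniformly in $(f,t)$, hence it is continuous in $(f,t)$. The functional equation then extends $V_\sigma$ uniquely to all $t\in\R$.
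\end{proof}

For small $t$, the vectors $V_s(t),V_c(t),V_u(t)$ form a basis, and $E^u(w(t))$ is spanned by a unique vector of the form
\[
V_u(t)+\theta_f(t)V_s(t)+\theta'_f(t)V_c(t).
\]
Since $DF$ is diagonal in this frame and preserves $E^u$, the same is true for all $t$. The function $\theta_f(t)$ is continuous in $(f,t)$. It is an analogue of the templates of Tsujii and Zhang \cite{TZ23}.

Suppose that $g\in\cZ^\infty(f)$ fixes $p$, and let $a_s,a_c,a_u$ be the eigenvalues of $Dg(p)$. By \eqref{eq_ell}, we have $g(w(t))=w(a_st)$. The field $t\mapsto a_\sigma^{-1}Dg\,V_\sigma(t/a_s)$ is regular and satisfies the conditions of Lemma~\ref{lem_frame}. Hence $Dg\,V_\sigma(t)=a_\sigma V_\sigma(a_st)$. As $g$ preserves $E^u$, we conclude that
\begin{equation}\label{eq_template}
\theta_f(a_st)=\frac{a_s}{a_u}\,\theta_f(t)\qquad\text{for all }t\in\R.
\end{equation}

We will break this relation by a local perturbation. For that we need two orbits which do not come back near $p$ in the past. They are provided by the next lemma, which is an instance of Schmidt's game (compare \cite{Wu16}).

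\begin{lemma}\label{lem_game}
Let $I$ be a nontrivial compact interval, let $\gamma_1,\gamma_2\colon I\to M$ be $C^1$ parametrizations of arcs in leaves of $W^s$ with nonvanishing derivatives, and let $O\subset M$ be finite. Then there is $t\in I$ such that neither of the sequences $(f^{-n}\gamma_i(t))_{n\geq0}$ accumulates on $O$.
\end{lemma}

\begin{proof}
For an interval $I'\subset I$, let $L_i(I',n)$ be the length of $f^{-n}\gamma_i(I')$. When $n$ increases by $1$, it is multiplied by a factor in $[e^\kappa,e^\Lambda]$. Since $J^s_f$ is H\"older, there is $D\geq1$ such that, whenever $L_i(I',n)\leq1$, the speed of $f^{-n}\gamma_i$ varies on $I'$ by a factor at most $D$.

Choose the constants in the following order. Take an integer $b$ with
\[
4\,|O|\,\big(1+\kappa^{-1}\log(Db)\big)<b.
\]
Take $\xi>0$ so small that $e^\Lambda Db\xi\leq1$, and that each stable arc of length at most $Db\xi$ has length at most twice the distance between its endpoints. Take $0<\rho<\xi/(4Db)$. Finally, take a compact interval $I_0\subset I$ with $0<L_i(I_0,0)\leq Db\xi$ for $i=1,2$.

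Given $I_j$, cut it into $b$ closed intervals of equal length. Say that $(i,n)$ is \emph{active at step $j$} if $\xi\leq L_i(I_j,n)\leq Db\xi$. There are at most $2(1+\kappa^{-1}\log(Db))$ active pairs. For an active pair and a point $z\in O$, the parameters $t\in I_j$ with $d(f^{-n}\gamma_i(t),z)\leq\rho$ lie in an interval of length at most $4\rho D|I_j|/\xi<|I_j|/b$. Such an interval meets at most two of the $b$ pieces. By the choice of $b$, some piece meets none of these intervals, and we take it as $I_{j+1}$.

Let $t$ be the point of $\bigcap_jI_j$. It is enough to check that, for each $i$ and all large $n$, the pair $(i,n)$ is active at some step. For $n$ large we have $L_i(I_0,n)\geq\xi$, so there is a last $j$ with $L_i(I_j,n)\geq\xi$. Suppose that $L_i(I_j,n)>Db\xi$, and let $n'\leq n$ be the first time at which this inequality holds. Then $n'\geq1$, so $L_i(I_j,n')\leq e^\Lambda Db\xi\leq1$. Therefore
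\[
L_i(I_{j+1},n)\geq L_i(I_{j+1},n')\geq \frac{L_i(I_j,n')}{Db}>\xi,
\]
which contradicts the choice of $j$. So $(i,n)$ is active at step $j$.
\end{proof}

A \emph{type} is a triple $\omega=(q,\epsilon_s,\epsilon_u)\in[0,1)\times\{\pm1\}^2$, and $(0,1,1)$ is the \emph{trivial} type. Let $\cU_\omega$ be the set of $f\in\cU$ for which \eqref{eq_template} \emph{fails} when
\[
a_s=\epsilon_s|\lambda_s|^q,\qquad a_u=\epsilon_u|\lambda_u|^q.
\]
By continuity of $\theta$, the condition $f\in\cU_\omega$ is open in the pair $(f,q)$.

\begin{lemma}\label{lem_dense}
If $\omega$ is not trivial, then $\cU_\omega$ is dense in $\cU$.
\end{lemma}

\begin{proof}
Let $f\in\cU\setminus\cU_\omega$, and let $O$ be the $f$-orbit of $p$. By Lemma~\ref{lem_game}, there is $t\neq0$ such that the backward orbits of $y=w(t)$ and $y'=w(a_st)$ do not accumulate on $O$. Their forward orbits converge to $O$. After replacing $t$ by $\lambda_s^nt$ with $n$ large, we may assume that $y$ lies in neither of the two $\alpha$-limit sets. There is then a closed ball $U$ around $y$ which is disjoint from $O$ and contains no point of the two orbits other than $y$.

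Let $\varphi$ be a diffeomorphism supported in $U$ and fixing $y$, whose derivative at $y$ fixes $V_s(t)$ and $V_c(t)$ and sends $V_u(t)$ to $V_u(t)+\beta V_s(t)$, where $\beta\neq0$. We can choose $\varphi$ so that it tends to the identity in the $C^\infty$ topology as $\beta\to0$. Put $\hat f=\varphi\circ f$.

The maps $\hat f$ and $f$ agree near $O$. So they have the same eigenvalues at $p$, and the same $w$ and $V_\sigma$ near $0$. The orbits of $y$ and $y'$ are the same for both maps. Along these orbits the derivatives agree, except at the point $f^{-1}(y)$. Now $w(t)$ and $V_\sigma(t)$ are determined by their germs at $0$ and by the derivatives along the \emph{forward} orbit, so they are unchanged. The unstable direction is determined by the derivatives along the \emph{backward} orbit, so at $y$ it is replaced by its image under $D\varphi$. This gives
\[
\theta_{\hat f}(t)=\theta_f(t)+\beta.
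\]

\emph{Case 1:} $a_s\neq1$. Since $0\leq q<1$, the number $a_s$ is not an integer power of $\lambda_s$. Moreover $f^i$ preserves the leaf $W^s(p)$ only when $\nu$ divides $i$. So $y'$ is not in the $f$-orbit of $y$, and nothing has changed along the orbit of $y'$. Thus $\theta_{\hat f}(a_st)=\theta_f(a_st)$. As \eqref{eq_template} holds for $f$, it fails for $\hat f$.

\emph{Case 2:} $a_s=1$. Then $\omega=(0,1,-1)$, and \eqref{eq_template} says that $\theta$ vanishes identically. This holds for $f$, so $\theta_{\hat f}(t)=\beta\neq0$, and it fails for $\hat f$.
\end{proof}

\begin{proof}[Proof of item~(\ref{it_trivial}) of Theorem \ref{thm_smale}]
By Lemma~\ref{lem_dense}, some map belongs to the four open sets $\cU_\omega$ with $q=\frac12$. So there are a nonempty open set $\cV\subset\cU$ and $0<\delta<\frac12$ such that $\cV\subset\cU_\omega$ for all types with $|q-\frac12|\leq\delta$. Let $\cW$ be the intersection of $\cV$ with the sets $\cU_\omega$, where $\omega$ runs over the finitely many nontrivial types for which $q$ is rational with denominator at most $1/\delta$. By Lemma~\ref{lem_dense} again, $\cW$ is open and nonempty. We show that $\cZ^\infty(f)=\langle f\rangle$ for every $f\in\cW$.

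An element of $\cZ^\infty(f)$ sends $p$ to a fixed point of $F$ with the same eigenvalues. By G2, this point is in the $f$-orbit of $p$. So it suffices to prove that the stabilizer $G$ of $p$ in $\cZ^\infty(f)$ equals $\langle F\rangle$.

Since $f$ is accessible and $p$ is hyperbolic, $f$ is in case~(\ref{it_cyclic}) of Theorem~\ref{thm_main}. Hence $\langle F\rangle$ has finite index in $G$, and each $g\in G$ has a positive power in $\langle F\rangle$. The eigenvalues of $Dg(p)$ therefore satisfy $|a_\sigma|=|\lambda_\sigma|^{q(g)}$, where $q\colon G\to\Q$ is a homomorphism with $q(F)=1$. Its image is $\frac1m\Z$ for some $m\geq1$. If $q(g)\in[0,1)$, then $g$ determines a type $\omega$, and $f\notin\cU_\omega$ by \eqref{eq_template}.

If $m>1/\delta$, then some $g\in G$ has $|q(g)-\frac12|\leq\delta$, which contradicts $f\in\cV$. So $m\leq1/\delta$. Given $g\in G$, multiply it by a power of $F$ so that $q(g)\in[0,1)$. By the definition of $\cW$, its type is trivial, that is, $a_s=a_u=1$. Lemma~\ref{lem_pin} now gives $g=\id$. Hence $G=\langle F\rangle$.
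\end{proof}

\end{document}
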